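\documentclass[12pt]{amsart}
\usepackage{amsfonts, amsmath, amsthm}

\newtheorem{pro}{Proposition}[section]
\newtheorem{thm}[pro]{Theorem}
\newtheorem{lem}[pro]{Lemma}
\newtheorem{cor}[pro]{Corollary}

\theoremstyle{definition}
\newtheorem{dfn}[pro]{Definition}
\newtheorem{rmk}[pro]{Remark}

\newcommand{\bdy}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}

\title[Rank two and Heegaard genus two]{Two-generator hyperbolic 3-manifolds have Heegaard genus two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be an orientable hyperbolic 3-manifold of finite volume. We show that if $\pi_1(M)$ is generated by two elements then $M$ has a Heegaard splitting of genus two. More generally, an orientation-preserving involution of an aspherical 3-manifold that inverts each of $k$ generators of the fundamental group is the hyperelliptic involution of a Heegaard splitting of genus $k$. It follows that a closed, orientable, irreducible 3-manifold of rank two has Heegaard genus two unless it is a graph manifold, and that every non-trivial two-generator knot in $S^3$ has tunnel number one.
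\end{abstract}

\maketitle

\section{Introduction}
\label{s:intro}

Let $M$ be a compact, connected, orientable 3-manifold. If $M$ has a Heegaard splitting of genus $g$ with a handlebody on one side, then $\pi_1(M)$ is generated by $g$ elements. Waldhausen \cite{Waldhausen} asked whether the converse holds. In other words, is the Heegaard genus determined by the {\it rank} of $M$, the least number of generators of $\pi_1(M)$? Bachman, Derby-Talbot and Sedgwick \cite{BDS} showed that when the JSJ pieces of a closed manifold are glued by sufficiently complicated maps, all of its Heegaard splittings come from splittings of the pieces. This leaves two sources of difficulty in understanding genus: the hyperbolic pieces themselves, and the gluings that are not complicated.

In general the answer to Waldhausen's question is no. Boileau and Zieschang \cite{BZ} found Seifert fibered spaces of rank two and genus three, Weidmann \cite{Weidmann} found further graph manifolds of this kind, and Li \cite{Li} found hyperbolic manifolds whose genus exceeds their rank. It has long been conjectured, however, that a hyperbolic manifold of rank {\it two} has genus two; see \cite{BW}, \cite{Souto}. Adams \cite{Adams} treated the case where both generators are parabolic. Agol proved the conjecture for closed manifolds whose volume is large in terms of a lower bound on the injectivity radius (see \cite{Souto}), and Biringer and Souto \cite{BS} bounded genus in terms of rank and injectivity radius. Recently Zevenbergen \cite{Zevenbergen} showed that rank equals genus for all but finitely many closed arithmetic manifolds of each rank. For manifolds of rank two with a non-trivial JSJ decomposition, Boileau and Weidmann \cite{BW} reduced the question to one about hyperbolic pieces.

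In this paper we prove the conjecture, for closed and cusped manifolds alike. The only feature of hyperbolic geometry that we use is that any two generators are inverted by an isometric involution. Our first theorem turns such an involution into a Heegaard splitting.

\begin{thm}
\label{t:inversion}
Let $M$ be a compact, connected, orientable, aspherical 3-manifold with no spheres in its boundary. Let $\tau$ be a non-trivial smooth orientation-preserving involution of $M$ fixing a point $p$. Suppose $\pi_1(M,p)$ is generated by elements $a_1,\dots,a_k$ with $\tau_*(a_i)=a_i^{-1}$ for all $i$. Then $M$ has a Heegaard surface $S$ of genus $k$, bounding a handlebody, such that $\tau(S)=S$ and $S/\tau$ is a sphere.
\end{thm}

For closed graph manifolds and $k=2$ this is due to Boileau, Jang and Weidmann \cite{BJW}. The proof occupies Sections \ref{s:spheres} and \ref{s:proof}. We first use the generators to build a singular sphere in $M/\tau$ that meets a handle structure much as a normal surface does. We then remove its self-intersections one at a time by cut and paste, without ever discarding a piece, and while preserving a combinatorial form of the generating property. That property forces the final embedded sphere to lift to a Heegaard surface. The argument is elementary, and it is strong enough to recover the Poincar\'e Conjecture (see Remark \ref{r:poincare}).

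Several of the ingredients are classical. The generating property is expressed by Stallings folds \cite{Stallings}, and is close to the equivalence relation that Po\'enaru \cite{Poenaru} associates to a singular map. The cut and paste operations are versions of the diamond move on spherical diagrams \cite{CH} and of Dehn's method for uncrossing a plane curve \cite{Dehn}. As in the analysis of normal curves in \cite{BDS}, the three-dimensional input is that these curves lie on 2-spheres.

In Section \ref{s:hyperbolic} we deduce the main result:

\begin{thm}
\label{t:hyperbolic}
Let $M$ be a compact, orientable 3-manifold whose interior has a complete hyperbolic metric of finite volume. If $\pi_1(M)$ is generated by two elements, then $M$ has a Heegaard surface of genus two that bounds a handlebody.
\end{thm}

In Section \ref{s:JSJ} we apply Theorem \ref{t:inversion} to the case left open by Boileau and Weidmann. This shows that in rank two Waldhausen's question fails only for graph manifolds, a class which for us includes Seifert fibered spaces and Sol manifolds.

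\begin{thm}
\label{t:JSJ}
Let $M$ be a compact, orientable, irreducible 3-manifold of rank two whose boundary is empty or consists of tori. Then either $M$ has a Heegaard splitting of genus two or $M$ is a graph manifold.
\end{thm}

For knots there are no exceptions. The following was conjectured by Scharlemann \cite{Scharlemann}; partial results for satellite knots are in \cite{BJ} and \cite{BW}.

\begin{cor}
\label{c:knots}
A non-trivial knot in $S^3$ has tunnel number one if and only if its group is generated by two elements.
\end{cor}

\section{Singular spheres in a handle structure}
\label{s:spheres}

In this section and the next, $M$, $\tau$ and $a_1,\dots,a_k$ are as in Theorem~\ref{t:inversion}, and $n=k+1$. The quotient $Q=M/\tau$ is a compact orientable 3-manifold, which we orient. The image $L \subset Q$ of the fixed set is a properly embedded 1-manifold, and $M \to Q$ is a double cover branched over $L$.

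Triangulate $Q$ with $L$ as a subcomplex, and add a cone on each component of $\bdy Q$. Call the resulting simplicial complex $\mathcal T$. We prolong $L$ along the cones on its endpoints, and identify $Q$ with the complement in $\mathcal T$ of small open neighborhoods of the cone points. Dual to $\mathcal T$ is a decomposition of $Q$ into a 0-handle $B$ for each tetrahedron, a 1-handle $D \times [0,1]$ for each triangle, a 2-handle $D^2 \times [0,1]$ for each edge, and an {\it outer piece} for each vertex.

The co-core $\{0\} \times [0,1]$ of a 2-handle lies in the corresponding edge. We call the 2-handle {\it singular} if that edge lies in $L$. An outer piece is either a ball that meets $L$ in an unknotted arc or not at all, or a collar of a component of $\bdy Q$ that meets $L$ in vertical arcs.

Let $H$ be the union of the 0-handles and 1-handles, and let $\Gamma$ be its core graph, based at some vertex. The attaching curve of a 2-handle $P$ determines a cycle $r_P$ in $\Gamma$. Since $\mathcal T$ is simplicial, each 1-handle joins two distinct 0-handles. Since any two faces of a tetrahedron share an edge, any two edges at a vertex of $\Gamma$ are consecutive edges of some $r_P$.

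\begin{dfn}
A {\it lasso} is a based loop in $\Gamma$ that follows an edge path, goes once or twice around some $r_P$, and returns along the same path. It is {\it meridional} if $P$ is singular and it goes around once. It is {\it trivial} if $P$ is singular and it goes around twice, or if $P$ is not singular and it goes around once.
\end{dfn}

\begin{lem}
\label{l:lassos}
The group $\pi_1(\Gamma)$ is generated by $n$ meridional lassos together with finitely many trivial lassos.
\end{lem}

\begin{proof}
Let $G$ be the group of all lifts of the identity and of $\tau$ to the universal cover $\widetilde M$. This is the orbifold fundamental group of $M/\tau$, that is, the quotient of $\pi_1(Q - L)$ by the squares of the meridians. Hence $G=\pi_1(\Gamma)/N$, where $N$ is the subgroup generated by the trivial lassos. The non-trivial elements of $G$ that fix a point of $\widetilde M$ are the images of the meridional lassos.

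Let $t$ be the lift of $\tau$ fixing the base point of $\widetilde M$ over $p$. Then $ta_it^{-1}=a_i^{-1}$, so $t, a_1t,\dots,a_kt$ are $n$ involutions that generate $G$. Each has a fixed point, because $\mathbb Z/2$ cannot act freely on a contractible manifold. Thus $n$ meridional lassos and $N$ together generate $\pi_1(\Gamma)$. As this group is finitely generated, finitely many trivial lassos suffice.
\end{proof}

We now describe our surfaces. The relation $r_P^2=1$ for a singular 2-handle will be carried by a disk with a branch point on $L$.

\begin{dfn}
A {\it simple sheet} in a 2-handle $D^2 \times [0,1]$ is a disk $D^2 \times \{h\}$. A {\it double sheet} in a singular 2-handle is the image of the unit disk $D^2 \subset \mathbb C$ under
\[z \mapsto (z^2,\; h+\delta \operatorname{Im} z),\]
where $\delta>0$ is small. It crosses itself along the radius $[0,1] \times \{h\}$. We choose coordinates so that this radius ends on a 0-handle. After an isotopy, every sheet meets each 1-handle $D \times [0,1]$ in arcs $\{x\} \times [0,1]$ with $x \in \bdy D$. We call these points $x$ the {\it marked points} of the sheet.
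\end{dfn}

\begin{dfn}
\label{d:pattern}
A {\it pattern} consists of
\begin{enumerate}
\item finitely many disjoint sheets, with at least one sheet and an even number of simple sheets in each 2-handle, and
\item for each 1-handle $D \times [0,1]$, a collection of embedded arcs in $D$ joining the marked points in pairs. These arcs are in general position, and every two of them cross at least once.
\end{enumerate}
The union of the sheets and of the strips $a \times [0,1]$, for all such arcs $a$, is denoted $X$.
\end{dfn}

The complex $X$ has two kinds of {\it double arcs}. A {\it long} double arc has the form $\{x\} \times [0,1]$, where $x \in D$ is a crossing point. Its two {\it ends} lie on different 0-handles. A {\it short} double arc is the double arc of a double sheet. It has just one end on a 0-handle, and we do not count the branch point as an end.

For each 0-handle $B$, the set $\Lambda_B=X \cap \bdy B$ is a 4-valent graph in the sphere $\bdy B$. The vertices of these graphs are the ends of the double arcs. We call their edges {\it segments}.

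Four wings of $X$ meet along a double arc, and there are three ways to match them in two pairs. One matches opposite wings; we then say the double arc is {\it crossed}. In the other two cases it is {\it smoothed}. One smoothing of a short double arc turns the double sheet into two parallel simple sheets, and we then say the sheet is {\it separated}. The other turns it into a single disk, and we then say it is {\it notched}. To picture a notched sheet, remove a neighborhood of the radius $[0,1] \times \{h\}$ from $D^2 \times \{h\}$, and take the frontier in the 2-handle of a thin neighborhood of what remains. A notched sheet is disjoint from $L$, which passes through the notch.

\begin{dfn}
A {\it state} $s$ is a choice of matching at every double arc. Cutting $X$ along the double arcs and regluing according to $s$ gives a compact surface. Its boundary components are the {\it circuits} of $s$. Capping off each circuit by a disk gives a closed surface $\Sigma(s)$.
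\end{dfn}

Each circuit is a closed curve in some $\Lambda_B$, and each segment lies on exactly one circuit. At each vertex $s$ joins the four segments into two {\it strands}. Regluing along a long double arc does not change Euler characteristic, so
\begin{equation}
\label{e:chi}
\chi(\Sigma(s))=\chi_0+\#\{\text{circuits}\}+\#\{\text{separated sheets}\},
\end{equation}
where $\chi_0$ depends only on the pattern.

\begin{dfn}
For a state $s$, let $\approx_s$ be the smallest equivalence relation on the set of segments such that
\begin{enumerate}
\item[(Z1)] segments on the same circuit of $s$ are equivalent, and
\item[(Z2)] if the four segments at one end of a long double arc are all equivalent, then so are the four segments at its other end.
\end{enumerate}
We say $s$ {\it zips} if any two segments on the same 0-handle are equivalent. We say $s$ is {\it admissible} if it zips, has no separated sheets, and $\chi(\Sigma(s))=2$.
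\end{dfn}

\begin{lem}
\label{l:connected}
If $s$ zips then $\Sigma(s)$ is connected. In particular $\chi(\Sigma(s)) \le 2$, and if $s$ is admissible then $\Sigma(s)$ is a sphere.
\end{lem}

\begin{proof}
The relation of lying in the same component of $\Sigma(s)$ satisfies (Z1) and (Z2). Hence all segments on a given 0-handle lie in one component. Adjacent 0-handles are joined by strips, $\Gamma$ is connected, and every component of $\Sigma(s)$ contains a segment.
\end{proof}

\begin{pro}
\label{p:start}
There is a pattern that has an admissible state and has exactly $2n$ simple sheets in singular 2-handles.
\end{pro}

\begin{proof}
By a {\it system} we mean a collection of disjoint sheets together with a pairing of the marked points on each disk $D$. Joining paired points by strips and capping off the circuits gives a closed surface. A system also determines a graph $K$, with a vertex for each circuit and an edge for each strip, and a map $K \to \Gamma$.

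A {\it dipole} on a 2-handle $P$ is the system made of two sheets of the same kind in $P$, with each marked point of one paired to the corresponding point of the other. Its surface is a sphere. Its graph is a circle that goes around $r_P$ once if the sheets are simple, and twice if they are double. Call a dipole {\it trivial} unless it consists of simple sheets in a singular 2-handle. Every 2-handle carries a trivial dipole.

Suppose two systems with disjoint sheets have spheres as their surfaces, and their graphs have edges $e$ and $e'$ over the same edge of $\Gamma$. Their {\it sum} along $e$ and $e'$ is obtained by exchanging partners between the two corresponding pairs of marked points. This joins two circuits into one at each end of the 1-handle, so the new surface is again a sphere. The new graph is obtained from the two old ones by identifying the ends of $e$ with the corresponding ends of $e'$.

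Start with a trivial dipole whose graph $K$ has a vertex $v_0$ over the base point. Let $v$ be a vertex of $K$, and let $d$ be an edge of $\Gamma$ at the image of $v$. We can arrange that $K$ has an edge at $v$ over $d$. Indeed, $K$ has some edge $e$ at $v$, over an edge $d'$. If $d' \ne d$, we sum along $e$ with a trivial dipole in which $d'$ and $d$ are consecutive. Repeating this, we can make any edge path from the base point of $\Gamma$ lift to a path from $v_0$.

Now take one of the lassos given by Lemma \ref{l:lassos}. Lift its initial path, together with the first edge of its circuit around $r_P$, and sum along the lift of that edge with the dipole that goes around $r_P$ the same number of times as the lasso. The lasso now lifts to a loop at $v_0$, and later sums do not affect this. Do so for every lasso. Finally, in the same way, sum with a trivial dipole on every 2-handle. We obtain a system whose surface is a sphere and for which $\pi_1(K,v_0) \to \pi_1(\Gamma)$ is onto. Exactly $n$ non-trivial dipoles were used.

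Draw arcs in each $D$ realizing the pairing, and perform finger moves so that every two of them cross. This gives a pattern. Let $s$ be the state in which every double arc is crossed. Then $\Sigma(s)$ is our sphere, and the circuits of $s$ are the vertices of $K$. It remains to show that $s$ zips.

By (Z1), $\approx_s$ defines an equivalence relation on the vertices of $K$, and equivalent vertices have the same image in $\Gamma$. Two distinct edges of $K$ over the same edge of $\Gamma$ correspond to strips that share a long double arc. So by (Z2), if they have equivalent ends on one side, then they have equivalent ends on the other. Form a graph $\overline K$ by identifying equivalent vertices, and then identifying edges with the same ends and the same image. The map $\overline K \to \Gamma$ is locally injective and $\pi_1$-surjective, and $\overline K$ is connected. Such a map of graphs is injective, because reduced paths have reduced images and have at most one lift from a given vertex \cite{Stallings}. Thus all circuits on any one 0-handle are equivalent.
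\end{proof}

\section{Proof of Theorem \ref{t:inversion}.}
\label{s:proof}

Fix a pattern as in Proposition \ref{p:start}. It has finitely many states. Call an admissible state {\it minimal} if it has the least number of crossed double arcs among all admissible states. The proof has two parts. We show that a minimal state has no crossed double arcs, and then that the resulting embedded sphere lifts to a Heegaard surface.

\subsection{Removing the crossings.}\

Recall what happens to the circuits when the matching at a vertex is changed. If the two strands lie on different circuits, then either change joins these circuits into one. If they lie on the same circuit, then one change splits it in two, and the other leaves a single circuit with the same segments.

\begin{lem}
\label{l:moves}
Let $s$ be admissible. Let $y$ be an end of a double arc $\eps$, and suppose both strands at $y$ lie on the same circuit $c$.
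\begin{enumerate}
\item If $\eps$ is long and the strands at its other end lie on different circuits, then changing the matching at $\eps$ to the one that splits $c$ gives an admissible state.
\item If $\eps$ is crossed, then one of its two smoothings gives an admissible state.
\end{enumerate}
\end{lem}

\begin{proof}
We begin with an observation. Suppose $\eps$ is long, $s'$ differs from $s$ only at $\eps$, and at some end of $\eps$ both strands of $s'$ lie on the same circuit. Then $s'$ zips. Indeed, by (Z1) and (Z2), each of $\approx_s$ and $\approx_{s'}$ makes the four segments at either end of $\eps$ equivalent to one another. Since the states agree elsewhere, each of these relations satisfies the conditions that define the other, and so they are equal.

In (1), the change splits a circuit at $y$ and joins two circuits at the other end. The new state zips by the observation, and by \eqref{e:chi} its Euler characteristic is still 2.

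We now prove (2). If the hypothesis of (1) holds we are done. Suppose next that $\eps$ is long and both strands at its other end lie on one circuit $c'$. Note that $c' \neq c$, as they lie on different 0-handles. Consider the smoothing that splits $c$. If it did not split $c'$, then it would give a state that zips, by the observation, and has Euler characteristic 3. This contradicts Lemma \ref{l:connected}. So one smoothing splits both $c$ and $c'$, and the other splits neither. The latter leaves the partition of the segments into circuits unchanged, so it gives an admissible state.

Finally suppose $\eps$ is short. If separating the sheet did not split $c$, then it would leave the partition into circuits unchanged. The resulting state would zip, and by \eqref{e:chi} it would have Euler characteristic 3, which is again impossible. So separating splits $c$, and notching does not. Notching therefore gives an admissible state.
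\end{proof}

\begin{cor}
\label{c:simple}
In a minimal state, the two strands at a crossed vertex lie on different circuits. \qed
\end{cor}

We draw a state on the spheres $\bdy B$ as follows. In a small disk around each smoothed vertex, draw the two strands as disjoint arcs. The {\it bridge} at this vertex is a short arc in the disk that joins the two strands. Thus circuits meet themselves and each other only at crossed vertices, and the interior of a bridge meets no circuit. To {\it switch} a smoothed double arc is to change it to its other smoothing. This alters the circuits by surgery along the bridge at each end.

From now on, fix a minimal state $s$, and orient the sphere $\Sigma(s)$. This orients the circuits. As each sphere $\bdy B$ is oriented, every circuit of $s$ has a left side and a right side, which we call its $+$ side and its $-$ side. A bridge is {\it positive} if it meets both of its strands from the $+$ side, and {\it negative} if it meets both from the $-$ side.

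Let $a \times [0,1]$ be one of the strips of $\Sigma(s)$ in a 1-handle $D \times [0,1]$. It induces opposite orientations on $a$ at its two ends, and the two adjacent 0-handles induce opposite orientations on $D$. So the $+$ side of $a$ is the same at both ends. It follows that if the bridge at one end of a smoothed long double arc is positive (or negative), then so is the bridge at the other end.

Next we carry out the zipping one step at a time. Let $\mathcal P_0$ be the partition of the segments into circuits of $s$. Given $\mathcal P_{i-1}$, suppose there is a long double arc whose two strands lie in the same class at one end, and in different classes at the other. Choose such an arc $\eps_i$, and call these ends $y_i$ and $z_i$, respectively. Let $\mathcal P_i$ be obtained by uniting the two classes at $z_i$. The arcs $\eps_i$ are distinct, so the process stops at some partition $\mathcal P_m$. This partition satisfies (Z1) and (Z2). Since $s$ zips, each class of $\mathcal P_m$ consists of all the segments on one 0-handle.

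\begin{lem}
\label{l:induction}
The following hold for $0 \le i \le m$.
\begin{enumerate}
\item[(a)] The two strands at a crossed vertex of $s$ lie in different classes of $\mathcal P_i$.
\item[(b)] Each of $\eps_1,\dots,\eps_i$ is smoothed in $s$, and its two bridges are either both positive or both negative. We call this the sign of the arc.
\item[(c)] For each sign $\sigma$, let $s_i^\sigma$ be obtained from $s$ by switching those of $\eps_1,\dots,\eps_i$ that have sign $\sigma$. Then $s_i^\sigma$ is minimal.
\item[(d)] If $i \ge 1$ and $\eps_i$ has sign $\sigma$, then in $s_{i-1}^\sigma$ the strands at $y_i$ lie on one circuit, and the strands at $z_i$ lie on different circuits.
\end{enumerate}
\end{lem}

\begin{proof}
For $i=0$ this is Corollary \ref{c:simple}. Assume the lemma holds for $i-1$.

For a class $C$ of $\mathcal P_{i-1}$, let $\Theta(C)$ be the union of the circuits of $s$ in $C$ and the bridges of $\eps_1,\dots,\eps_{i-1}$ that are attached to them. Each such bridge has both endpoints on circuits in $C$. By the construction of $\mathcal P_{i-1}$ the set $\Theta(C)$ is connected, and by (a) it is a graph embedded in a sphere $\bdy B$. Its faces are therefore open disks.

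A walk around the boundary of a face follows circuits and crosses bridges. By (b) it stays always on the $+$ side of the circuits, or always on the $-$ side. So each face has a sign. The walks around the faces of sign $\sigma$ are the curves obtained from the circuits in $C$ by surgery along the bridges in $\Theta(C)$ of sign $\sigma$. In other words:
\begin{quote}
$(*)$ The circuits of $s_{i-1}^\sigma$ in $C$ are the boundary walks of the faces of $\Theta(C)$ of sign $\sigma$.
\end{quote}

Both strands at $y_i$ lie in one class $C$ of $\mathcal P_{i-1}$. By (a) for $i-1$, the arc $\eps_i$ is smoothed. The interior of the bridge at $y_i$ misses $\Theta(C)$, so it lies in a single face. Let $\sigma$ be the sign of this face. Then the bridge at $y_i$ has sign $\sigma$, and hence so does the bridge at $z_i$. This proves (b).

By $(*)$, both strands at $y_i$ lie on one circuit of $s_{i-1}^\sigma$. The strands at $z_i$ lie in different classes $C'$ and $C''$ of $\mathcal P_{i-1}$, and so on different circuits of $s_{i-1}^\sigma$. This proves (d).

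By Corollary \ref{c:simple}, the circuit of $s_{i-1}^\sigma$ at $y_i$ is a simple closed curve in a sphere, so surgery along the bridge splits it. By Lemma \ref{l:moves}(1), $s_i^\sigma$ is admissible. It has the same crossed arcs as $s$, so it is minimal. Since $s_i^{-\sigma}=s_{i-1}^{-\sigma}$, this proves (c).

To prove (a) we must show that $\Theta'=\Theta(C')$ and $\Theta''=\Theta(C'')$ are disjoint. Let $\beta$ be the bridge at $z_i$, with endpoints $q' \in \Theta'$ and $q'' \in \Theta''$. Then $\beta - q'$ lies in a face $R'$ of $\Theta'$, and $\beta - q''$ lies in a face $R''$ of $\Theta''$. Both faces have sign $\sigma$. Their frontiers $\bdy R'$ and $\bdy R''$ are connected sets, containing $q'$ and $q''$ respectively.

By $(*)$, the boundary walks of $R'$ and $R''$ are the two circuits of $s_{i-1}^\sigma$ at $z_i$. In $s_i^\sigma$ they are joined into a single circuit. A point of $\bdy R' \cap \bdy R''$ would be a crossed vertex with both strands on this circuit. As $s_i^\sigma$ is minimal, Corollary \ref{c:simple} shows that $\bdy R' \cap \bdy R''=\emptyset$.

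Now $\bdy R''$ is connected, misses $\bdy R'$, and contains the point $q'' \in R'$. Hence $\bdy R'' \subset R'$, and so $\bdy R''$ misses $\Theta'$. Then $\Theta'$ is connected, misses $\bdy R''$, and contains the point $q' \in R''$. Hence $\Theta' \subset R''$, and so $\Theta'$ misses $\Theta''$.
\end{proof}

Every double arc has an end on some 0-handle. Part (a) with $i=m$ therefore gives:

\begin{cor}
\label{c:uncrossed}
The state $s$ has no crossed double arcs. \qed
\end{cor}

\subsection{The embedded surface.}\

Let $t$ be any state without crossed double arcs. Smooth $X$ as prescribed by $t$, and fill in the circuits with disjoint disks in the 0-handles. This gives an embedded copy $F(t) \subset Q$ of $\Sigma(t)$. Disjoint disks in a ball are determined up to isotopy by their boundaries, so the choice of disks does not matter.

\begin{lem}
\label{l:switch}
Let $t$ be a state without crossed double arcs. Let $\eps$ be a long double arc, or the double arc of a notched sheet, and suppose both strands at an end $y$ of $\eps$ lie on the same circuit. Let $t'$ be obtained by switching $\eps$.
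\begin{enumerate}
\item If $\eps$ is long and the strands at its other end lie on different circuits, then $F(t')$ is isotopic to $F(t)$ by an isotopy supported away from $L$.
\item Otherwise $F(t')$ is obtained from $F(t)$ by surgery along a disk. This disk contains the bridge at $y$, meets $F(t)$ only in its boundary, and meets $L$ transversally in at most one point.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\beta \subset \bdy B$ be the bridge at $y$. The disks of $F(t) \cap B$ cut $B$ into balls. The arc $\beta$ lies in the boundary of one of these balls, and both of its endpoints are on the same disk of $F(t) \cap B$. Hence $\beta$ and an arc of that disk bound a disk $E \subset B$ whose interior misses $F(t)$.

Suppose $\eps$ is long. Let $R=\beta \times [0,1]$ be the rectangle in the 1-handle that joins $\beta$ to the bridge $\beta' \subset \bdy B'$ at the other end. In case (1), push $F(t)$ across $E \cup R$ into $B'$. This cuts one disk in $B$ in two, switches $\eps$, and joins two different disks in $B'$ by a band. The result meets each 0-handle in disks, so it is $F(t')$. In case (2) there is a disk $E' \subset B'$ at $\beta'$, constructed like $E$. Surgery along $E \cup R \cup E'$ switches $\eps$ and cuts one disk in each of $B$ and $B'$ in two. So it gives $F(t')$.

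Suppose $\eps$ is short. Then $\beta$ runs across the mouth of the notch. Together with the edge of the notch it bounds a level disk $R$ in the 2-handle, which meets $L$ once. Surgery along $E \cup R$ separates the sheet and cuts one disk in $B$ in two. So it gives $F(t')$.
\end{proof}

We can now finish the proof of Theorem \ref{t:inversion}. By Lemma \ref{l:connected} and Corollary \ref{c:uncrossed}, $F=F(s)$ is an embedded sphere. All of its double sheets are notched, so it meets $L$ transversally in exactly $2n$ points. Its preimage $S \subset M$ is thus a connected, $\tau$-invariant surface of genus $n-1=k$, and $S/\tau=F$.

By Definition \ref{d:pattern}, $F$ meets each edge of $\mathcal T$ an even number of times. Hence $F$ separates $Q$, and all the outer pieces lie on the same side of it. Write $Q=Q^+ \cup_F Q^-$, where $Q^\pm$ lies on the $\pm$ side of the circuits. Each bridge lies in $Q^+$ or in $Q^-$. So now every double arc, and not only $\eps_1,\dots,\eps_m$, has a sign. We will show that the preimage of $Q^+$ is a compression body. The argument for $Q^-$ is the same.

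Switch all the positive double arcs, one at a time. Begin with those among $\eps_1,\dots,\eps_m$, in order. By Lemmas \ref{l:induction}(d) and \ref{l:switch}(1), these switches change $Q^+$ by an isotopy away from $L$.

Then switch the remaining positive arcs in any order. At each stage consider the graph on $\bdy B$ formed by the circuits of $s$, the bridges of $\eps_1,\dots,\eps_m$, and the bridges of the other arcs switched so far. This graph is connected. As in $(*)$, the current circuits on $\bdy B$ are the boundary walks of its positive faces. A positive bridge that has not yet been switched lies in one of these faces, so both of its strands lie on the same circuit. By Lemma \ref{l:switch}(2), each of these switches cuts the $+$ side along a disk that meets $L$ at most once.

Let $t$ be the final state, and let $Q'$ be the $+$ side of $F(t)$. We claim that each component of $Q'$ is a ball meeting $L$ in at most one unknotted arc, or a collar of a component of $\bdy Q$ meeting $L$ in vertical arcs.

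Consider first the part of $Q'$ outside $H$. No bridge of $t$ lies on the $+$ side. So if a sheet is still notched, then $Q'$ is on the side away from the notch. Every other sheet is now a level disk or a pair of level disks. A component of $Q'$ outside $H$ is therefore one of the following: a ball cut off by a notched sheet; a layer of a 2-handle between two consecutive level disks; or an outer piece together with the end layers of the adjacent 2-handles. Each of these has the stated form.

Next, $Q'$ meets a 1-handle $D \times [0,1]$ in products $U \times [0,1]$. Since no bridge of $t$ lies on the $+$ side, each $U$ is, up to rounding its corners, one of the regions into which the arcs of the pattern cut $D$. The union of these arcs is connected, so $U$ is a disk that meets $\bdy D$ in at most one arc. Thus $U \times [0,1]$ is a ball that is attached to the part of $Q'$ outside $H$ along one disk, or not at all.

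Finally, the circuits of $t$ bound disjoint disks on their $+$ sides in each $\bdy B$, namely the positive faces. So $Q'$ meets $B$ in balls, each attached to the rest of $Q'$ along one disk. Attaching a ball that misses $L$ along a disk changes nothing up to homeomorphism, and the claim follows.

The preimage of $Q'$ in $M$ is thus a disjoint union of balls and collars of components of $\bdy M$. Up to isotopy, $Q^+$ is recovered from $Q'$ by attaching 1-handles along $F(t)$, each of which misses $L$ or meets it in its core. Such a 1-handle lifts to two 1-handles or to one. The preimage of $Q^+$ is connected, since $S$ and $M$ are. It is therefore a compression body with positive boundary $S$.

So $S$ is a Heegaard surface. One of $Q^+$ and $Q^-$ contains no outer piece, and its preimage is a handlebody. This proves Theorem \ref{t:inversion}. \qed

\begin{rmk}
\label{r:poincare}
Asphericity and the generators $a_i$ were used only in Lemma~\ref{l:lassos}, and geometrization was not used at all. If $Q$ is a closed, simply connected 3-manifold and $L$ is empty, then the conclusion of that lemma holds with $n=0$. The argument above then shows that $Q^+$ and $Q^-$ are balls. So it includes a combinatorial proof of the Poincar\'e Conjecture, which is Perelman's theorem \cite{Perelman} and the rank zero case of Waldhausen's question. The step that carries this weight is Lemma \ref{l:induction}.
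\end{rmk}

\begin{rmk}
The argument does not show that rank equals genus in general, which would contradict \cite{BZ} and \cite{Li}. Lemma \ref{l:moves}(2) needs $\Sigma(s)$ to be a sphere. On a surface of positive genus, the two copies of a double arc can close up to a non-separating loop. One smoothing then lowers the genus and can destroy the zipping, while the other makes the surface non-orientable, so that circuits no longer have consistent sides. The role of $\tau$ is to replace a surface of genus $k$ by a sphere.
\end{rmk}

\section{Hyperbolic 3-manifolds of rank two have genus two.}
\label{s:hyperbolic}

The following lemma is well known and goes back to J\o rgensen; see \cite[Chapter 5]{Thurston}.

\begin{lem}
\label{l:jorgensen}
Suppose $a,b \in PSL_2(\mathbb C)$ have no common fixed point on the sphere at infinity. Then there is a rotation $u$ of order two with $uau^{-1}=a^{-1}$ and $ubu^{-1}=b^{-1}$.
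\end{lem}

\begin{proof}
Lift $a$ and $b$ to $SL_2(\mathbb C)$, and let $u=ab-ba$. Then $\det u=2-\tr[a,b]$, which is non-zero as there is no common fixed point. The matrices $u$, $ua$ and $ub$ have trace zero, so each has square $-(\det u)I$. The equations $(ua)^2=u^2=(ub)^2$ are the desired relations.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:hyperbolic}]
Regard $\pi_1(M)$ as a torsion-free lattice in $PSL_2(\mathbb C)$, generated by $a$ and $b$. A lattice fixes no point at infinity, so Lemma \ref{l:jorgensen} gives a rotation $u$. It normalizes the lattice and does not belong to it. Hence it induces a non-trivial, orientation-preserving, isometric involution $\tau$ of the quotient.

Identify $M$ with the complement of disjoint open horoball neighborhoods of the cusps, all of the same small volume. Then $\tau$ preserves $M$. Take as base point the image of a point on the axis of $u$ that lies outside the horoballs. This point is fixed by $\tau$, and $\tau_*$ inverts $a$ and $b$. Now apply Theorem \ref{t:inversion} with $k=2$.
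\end{proof}

A map of degree one is $\pi_1$-surjective, and a lattice is not cyclic. So we also obtain the following.

\begin{cor}
If a closed, orientable 3-manifold of Heegaard genus two admits a degree one map to a closed hyperbolic 3-manifold $N$, then $N$ has Heegaard genus two. \qed
\end{cor}

\section{Manifolds of rank two with non-trivial JSJ decompositions}
\label{s:JSJ}

In this section we prove Theorem \ref{t:JSJ} and Corollary \ref{c:knots}. We use the following theorem of Boileau and Weidmann. Their statement has a fourth case, involving a hyperbolic manifold that is irregularly covered by a hyperbolic 2-bridge link exterior. Millichap and Worden showed that there is no such manifold.

\begin{thm}
\label{t:BW}
\cite{BW}, \cite{MW} Let $M$ be a compact, orientable, irreducible 3-manifold of rank two whose boundary is empty or consists of tori. If $M$ has a non-trivial JSJ decomposition, then one of the following holds.
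\begin{enumerate}
\item $M$ has Heegaard genus two.
\item $M=Y \cup_T Z$ for a torus $T$. Here $Y$ is Seifert fibered over a disk with two cone points or an annulus with one cone point, and $Z$ is hyperbolic. The group $\pi_1(Z)$ is generated by two elements, one of which is a parabolic represented by the curve on $T$ that is glued to the fiber of $Y$.
\item $M$ is the union of two Seifert fibered spaces along a torus, and one of them fibers over a M\"obius band with at most one cone point.
\end{enumerate}
\end{thm}

\begin{lem}
\label{l:case2}
In case (2) of Theorem \ref{t:BW}, $M$ has a Heegaard splitting of genus two.
\end{lem}

\begin{proof}
Let $a$ and $b$ generate $\pi_1(Z)$, where $a$ is the given parabolic. Let $u$ be as in Lemma \ref{l:jorgensen}, and let $\tau_Z$ be the involution it induces on $Z$. Since $u$ inverts $a$, its axis ends at the fixed point of $a$. The axis meets the horosphere over $T$ centered there, in a point whose image $p \in T$ is fixed by $\tau_Z$. With this base point, $a$ lies in $\pi_1(T,p)$, and $\tau_Z$ inverts both $a$ and $b$. In Euclidean coordinates on $T$ with origin $p$, the involution $\tau_Z$ acts by $x \mapsto -x$.

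Draw the base of $Y$ as a round disk whose outer boundary corresponds to $T$. Place a cone point on the right half of the horizontal diameter. Center the other cone point, or the hole, on the left half. Reflection in this diameter is covered by an orientation-preserving involution $\tau_Y$ of $Y$ that reverses the fibers. Indeed, away from the exceptional fibers $Y$ is a product with $S^1$, and we take the product of the two reflections. This acts by $x \mapsto -x$ on each boundary torus, so it extends over the solid tori around the exceptional fibers.

Let $V \subset Y$ be the solid torus over the right half of the disk. It is invariant under $\tau_Y$, and the annulus $V \cap T$ contains a fixed point $q$. Isotope the gluing map to be affine and to take $q$ to $p$. Then $\tau_Y$ and $\tau_Z$ fit together to give an involution $\tau$ of $M$.

Let $v$ generate $\pi_1(V,p) \cong \mathbb Z$. The fiber class $a$ is a non-zero power of $v$, and $\tau$ reverses the fibers. So $\tau_*$ inverts $v$, as well as $b$.

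We claim that $v$ and $b$ generate $\pi_1(M,p)$. The subgroup they generate contains $a$, and hence contains $\pi_1(Z,p)$ and $\pi_1(T,p)$. Modulo the fiber, $\pi_1(Y,p)$ is a free product $\langle w \rangle * \langle w' \rangle$ of two cyclic groups. Here $\langle w \rangle$ is the image of $\pi_1(V,p)$, and $ww'$ generates the image of $\pi_1(T,p)$. So $v$ and $\pi_1(T,p)$ generate $\pi_1(Y,p)$, which proves the claim.

The manifold $M$ is orientable and irreducible with infinite fundamental group, so it is aspherical. Theorem \ref{t:inversion} now applies with $k=2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:JSJ}]
Suppose $M$ is not a graph manifold. By geometrization \cite{Perelman}, it is hyperbolic or has a non-trivial JSJ decomposition. In the first case apply Theorem \ref{t:hyperbolic}. In the second, (1) or (2) of Theorem \ref{t:BW} holds, and Lemma~\ref{l:case2} finishes the proof.
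\end{proof}

\begin{proof}[Proof of Corollary \ref{c:knots}]
A non-trivial knot has tunnel number one exactly when its exterior has a Heegaard splitting of genus two, and then its group has two generators.

Conversely, suppose the group of a non-trivial knot has two generators. Torus knots have tunnel number one, and hyperbolic knots are covered by Theorem \ref{t:hyperbolic}. The exterior of any other non-trivial knot has a non-trivial JSJ decomposition. Case (3) of Theorem \ref{t:BW} cannot occur, since the fibers over a core curve of the M\"obius band would form a Klein bottle in $S^3$. In the remaining cases the exterior has a splitting of genus two, directly or by Lemma \ref{l:case2}.
\end{proof}

\begin{thebibliography}{BDTS09}

\bibitem[Ada96]{Adams}
C.~Adams, \emph{Hyperbolic 3-manifolds with two generators}, Comm. Anal. Geom. \textbf{4} (1996), 181--206.

\bibitem[BDTS09]{BDS}
D.~Bachman, R.~Derby-Talbot and E.~Sedgwick, \emph{Heegaard structure respects complicated JSJ decompositions}, arXiv:0911.5078.

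\bibitem[BS17]{BS}
I.~Biringer and J.~Souto, \emph{Thick hyperbolic 3-manifolds with bounded rank}, arXiv:1708.01774.

\bibitem[BJ04]{BJ}
S.~Bleiler and A.~Jones, \emph{On two generator satellite knots}, Geom. Dedicata \textbf{104} (2004), 1--14.

\bibitem[BJW18]{BJW}
M.~Boileau, Y.~Jang and R.~Weidmann, \emph{Meridional rank and bridge number for a class of links}, Pacific J. Math. \textbf{292} (2018), 61--80.

\bibitem[BW05]{BW}
M.~Boileau and R.~Weidmann, \emph{The structure of 3-manifolds with two-generated fundamental group}, Topology \textbf{44} (2005), 283--320.

\bibitem[BZ84]{BZ}
M.~Boileau and H.~Zieschang, \emph{Heegaard genus of closed orientable Seifert 3-manifolds}, Invent. Math. \textbf{76} (1984), 455--468.

\bibitem[CH82]{CH}
D.~Collins and J.~Huebschmann, \emph{Spherical diagrams and identities among relations}, Math. Ann. \textbf{261} (1982), 155--183.

\bibitem[Deh36]{Dehn}
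M.~Dehn, \emph{\"Uber kombinatorische Topologie}, Acta Math. \textbf{67} (1936), 123--168.

\bibitem[Li13]{Li}
T.~Li, \emph{Rank and genus of 3-manifolds}, J. Amer. Math. Soc. \textbf{26} (2013), 777--829.

\bibitem[MW16]{MW}
C.~Millichap and W.~Worden, \emph{Hidden symmetries and commensurability of 2-bridge link complements}, Pacific J. Math. \textbf{285} (2016), 453--484.

\bibitem[Per03]{Perelman}
G.~Perelman, arXiv:math/0211159, arXiv:math/0303109 and arXiv:math/0307245.

\bibitem[Po\'e91]{Poenaru}
V.~Po\'enaru, \emph{On the equivalence relation forced by the singularities of a nondegenerate simplicial map}, Duke Math. J. \textbf{63} (1991), 421--429.

\bibitem[Sch84]{Scharlemann}
M.~Scharlemann, \emph{Tunnel number one knots satisfy the Poenaru conjecture}, Topology Appl. \textbf{18} (1984), 235--258.

\bibitem[Sou07]{Souto}
J.~Souto, \emph{Geometry, Heegaard splittings and rank of the fundamental group of hyperbolic 3-manifolds}, Geom. Topol. Monogr. \textbf{12} (2007), 351--399.

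\bibitem[Sta83]{Stallings}
J.~Stallings, \emph{Topology of finite graphs}, Invent. Math. \textbf{71} (1983), 551--565.

\bibitem[Thu79]{Thurston}
W.~Thurston, \emph{The geometry and topology of three-manifolds}, Princeton lecture notes, 1979.

\bibitem[Wal78]{Waldhausen}
F.~Waldhausen, \emph{Some problems on 3-manifolds}, Proc. Sympos. Pure Math. \textbf{32}, Part 2 (1978), 313--322.

\bibitem[Wei03]{Weidmann}
R.~Weidmann, \emph{Some 3-manifolds with 2-generated fundamental group}, Arch. Math. \textbf{81} (2003), 589--595.

\bibitem[Zev26]{Zevenbergen}
M.~Zevenbergen, \emph{Arithmetic hyperbolic manifolds with bounded rank}, arXiv:2610.18841.

\end{thebibliography}

\end{document}
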